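\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\mis}{\mathsf{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\distr}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cut}{\mathrm{Cut}}
\newcommand{\lb}{\underline{\beta}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Interpolation inequalities beyond the ideal case]{Sub-Riemannian interpolation inequalities\\ beyond the ideal case}
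\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interpolation inequalities for optimal transport on every complete non-branching sub-Riemannian manifold whose distance is locally Lipschitz outside the diagonal. This includes all complete real-analytic structures of step two. Abnormal minimizers are allowed, and may carry all of the mass. As an application, every Carnot group of step two satisfies a geodesic Brunn-Minkowski inequality, whose sharp exponent is the curvature exponent.

We also show that some hypothesis is necessary. We construct a complete smooth structure with the Sard property on which the Monge problem, for an absolutely continuous source, has infinitely many solutions, and every corresponding Wasserstein geodesic has a singular midpoint.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CEMS} discovered that the geometry of an $n$-dimensional Riemannian manifold limits how much mass can concentrate during optimal transport. If $T_t$ is the interpolation between the identity and the optimal map $T$ from $\mu_0$ to $\mu_1$, and $\rho_t$ is the density of $\mu_t=(T_t)_\sharp\mu_0$, then
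\begin{equation}\label{eq:CEMS}
\frac{1}{\rho_t(T_t(x))^{1/n}} \geq \frac{\beta_{1-t}(T(x),x)^{1/n}}{\rho_0(x)^{1/n}} + \frac{\beta_t(x,T(x))^{1/n}}{\rho_1(T(x))^{1/n}}, \qquad \mu_0\text{-a.e.},
\end{equation}
where the coefficients $\beta_t$ measure the distortion of volume along geodesics.

Balogh, Krist\'aly and Sipos \cite{BKS1} established such an inequality in the Heisenberg group. Barilari and Rizzi \cite[Thm.\ 4]{BR} then proved \eqref{eq:CEMS} on all \emph{ideal} sub-Riemannian manifolds, that is, the complete ones without non-constant abnormal minimizers. Their result has been extended to ideal sub-Finsler structures \cite{Lin}, and there is a counterpart for linear-quadratic costs \cite{RS}.

The ideal assumption fails for many basic examples, such as the free Carnot groups of step two and rank at least three. To our knowledge, the existing results for non-ideal structures concern products with a Euclidean factor: see \cite{BKS2} for corank one Carnot groups, and \cite[Sec.\ 7.2]{BR} for the Brunn-Minkowski inequality on generalized H-type groups. We address the following problem, raised in \cite[Sec.\ 1.6]{BR}:
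\begin{center}
\emph{Do interpolation inequalities survive when mass travels along abnormal geodesics?}
\end{center}
The answer is positive for a large class of structures, and negative in general.

\subsection{Interpolation inequalities}
Throughout, $M$ is a smooth $n$-dimensional manifold with a complete sub-Riemannian structure, possibly of varying rank. We denote the distance by $d$, and fix a smooth positive measure $\mis$. \emph{Geodesics} are minimizing, have constant speed, and are defined on $[0,1]$. Let $Z_t(A,B)$ be the set of the positions at time $t$ of all geodesics from $A$ to $B$. The distortion coefficient of \cite{BR} is
\[
\beta_t(x,y)=\limsup_{r\downarrow0}\frac{\mis(Z_t(x,\mathcal B_r(y)))}{\mis(\mathcal B_r(y))},
\]
where $\mathcal B_r(y)$ is the metric ball. It is continuous outside the cut locus $\cut(M)$, which is a closed nowhere dense subset of $M\times M$. In the non-ideal case the whole graph of $T$ may lie in $\cut(M)$. An example is a translation along the second factor of $\mathbb H\times\R$, where $\mathbb H$ is the Heisenberg group. On the cut locus we use the values inherited from its complement.

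\begin{definition}[Relaxed distortion coefficient]
For $x,y\in M$ and $t\in(0,1)$, let
\[
\lb_t(x,y):=\liminf_{\substack{(x',y')\to(x,y)\\ (x',y')\notin\cut(M)}}\beta_t(x',y').
\]
This function is lower semicontinuous, and it equals $\beta_t$ outside $\cut(M)$.
\end{definition}

\begin{definition}
The structure is \emph{Lipschitz} if $d$ is locally Lipschitz in charts outside the diagonal. It is \emph{non-branching} if any two geodesics which agree on a non-trivial interval are equal.
\end{definition}

Ideal structures have both properties. Structures of step two, and more generally medium-fat ones, are Lipschitz \cite{AL,Rif}. Real-analytic Lipschitz structures are non-branching, because their geodesics are normal (Lemma~\ref{l:branch}) and hence analytic. On Lipschitz structures the optimal map $T$ and the interpolation $T_t$ exist and are unique \cite{AL,FR}. We write $\mathcal P_c(M)$ for the compactly supported probability measures, and $\mathcal P_c^{ac}(M)$ for the absolutely continuous ones among them.

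\begin{theorem}[Interpolation inequality]\label{t:main}
Let $M$ be Lipschitz and non-branching. Let $\mu_0\in\mathcal P_c^{ac}(M)$, $\mu_1\in\mathcal P_c(M)$ and $t\in(0,1)$. Then $\mu_t=\rho_t\mis$ is absolutely continuous. If $\mu_1\in\mathcal P^{ac}_c(M)$, then
\begin{equation}\label{eq:main}
\frac{1}{\rho_t(T_t(x))^{1/n}} \geq \frac{\lb_{1-t}(T(x),x)^{1/n}}{\rho_0(x)^{1/n}} + \frac{\lb_t(x,T(x))^{1/n}}{\rho_1(T(x))^{1/n}}, \qquad \mu_0\text{-a.e.\ } x.
\end{equation}
For arbitrary $\mu_1$, the inequality holds without its last term.
\end{theorem}

In the ideal case, $(x,T(x))\notin\cut(M)$ for $\mu_0$-a.e.\ $x$ with $T(x)\ne x$, and at these points \eqref{eq:main} is the inequality of \cite{BR}. On non-branching spaces with a measure contraction property, absolute continuity and a one-term estimate were already known \cite{FJ,CM}. Theorem~\ref{t:main} gives both terms, and makes no curvature assumption.

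The proofs in \cite{CEMS,BR} rest on the semiconcavity of $d^2$, which makes $T_t$ differentiable almost everywhere on the moving set. Semiconcavity fails in every non-ideal Carnot group of step two \cite{MM}, and we never differentiate $T_t$. Instead, we attach to each transport geodesic a family of anisotropic boxes. They have size $r$ along the image of the differential of the end-point map, and size $r^2$ across it. We show that these boxes form a differentiation basis. When we blow up along them, the Kantorovich potential converges to a $C^{1,1}$ function, to which Jacobi fields can be applied.

\subsection{Geometric inequalities}
Let $\lb_t(A,B)$ be the infimum of $\lb_t$ over $A\times B$. We use the convention $0\cdot\infty=0$.

\begin{theorem}[Brunn-Minkowski inequality]\label{t:BM}
Let $M$ be Lipschitz and non-branching. For all non-empty Borel sets $A,B\subset M$ and $t\in(0,1)$,
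\[
\mis(Z_t(A,B))^{1/n}\ge \lb_{1-t}(B,A)^{1/n}\mis(A)^{1/n}+\lb_t(A,B)^{1/n}\mis(B)^{1/n}.
\]
\end{theorem}

The next result extends \cite[Thm.\ 9]{BR} from ideal to Lipschitz structures. Here the absence of branching is part of the conclusion.

\begin{theorem}[Equivalence of inequalities]\label{t:equiv}
Let $M$ be Lipschitz and $N\ge1$. The following statements, each required for all $t\in(0,1)$, are equivalent:
\begin{itemize}
\item[(i)] $\beta_t\ge t^N$ outside $\cut(M)$;
\item[(ii)] for all non-empty Borel sets $A,B$,
\begin{equation}\label{eq:BMN}
\mis(Z_t(A,B))^{1/n}\ge(1-t)^{N/n}\mis(A)^{1/n}+t^{N/n}\mis(B)^{1/n};
\end{equation}
\item[(iii)] $\mathrm{MCP}(0,N)$ holds, that is, $\mis(Z_t(x,B))\ge t^N\mis(B)$ for all points $x$ and Borel sets $B$.
\end{itemize}
If they hold, then $M$ is non-branching.
\end{theorem}

\subsection{Carnot groups}
Badreddine and Rifford \cite{BaR} proved that $\mathrm{MCP}(0,N)$ holds for some finite $N$ on Lipschitz Carnot groups with the Haar measure, and on compact real-analytic structures of step two with any smooth measure. The least such $N$ is called the \emph{curvature exponent}. Theorem~\ref{t:equiv} gives at once the following.

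\begin{cor}
On each of these spaces, and in particular on every Carnot group of step two, \eqref{eq:BMN} holds if and only if $N$ is at least the curvature exponent.
\end{cor}

This answers the first question of \cite[Sec.\ 1.5]{BR} for all Lipschitz Carnot groups. It cannot be extended to all Carnot groups, as the Engel group satisfies no measure contraction property \cite{BoR}. The curvature exponent can exceed the geodesic dimension, already in step two \cite{GZ}.

\subsection{Failure for general structures}
Beyond the Lipschitz case, the Monge problem is known to be well posed for certain rank two structures in dimension four \cite{Bad}. The general problem is recorded as open in \cite{HZ}. In \cite[Sec.\ 5.1]{BR} it is raised for structures with the minimizing Sard property. We settle both in the negative.

\begin{theorem}[Ill-posedness of the Monge problem]\label{t:counter}
There exist a complete smooth sub-Riemannian manifold $M$ and measures $\mu_0\in\mathcal P_c^{ac}(M)$, $\mu_1\in\mathcal P_c(M)$ such that:
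\begin{itemize}
\item[(i)] the abnormal curves issuing from any given point cover a negligible set;
\item[(ii)] for the cost $d^2$ there are infinitely many optimal maps from $\mu_0$ to $\mu_1$, as well as optimal plans which are not induced by maps;
\item[(iii)] for every Wasserstein geodesic from $\mu_0$ to $\mu_1$, the measure $\mu_{1/2}$ is singular.
\end{itemize}
Properties (ii) and (iii) can also be realized with a distribution of constant rank.
\end{theorem}

Hence Theorem~\ref{t:main} is false if its hypotheses on $M$ are dropped, or replaced by the Sard property.

\subsection{Afterwords}
Our results leave three questions open. The example of Theorem~\ref{t:counter} is neither Lipschitz nor non-branching, and we do not know whether one of the two hypotheses suffices in Theorem~\ref{t:main}. The example is not real-analytic, and we do not know whether it can be made so. Finally, its target measure is singular, and we do not know whether the Monge problem is well posed on every complete structure when \emph{both} measures are absolutely continuous.

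\section{Preliminaries}

We refer to \cite{ABB,Rif} for the standard facts recalled here. We write $\gamma_s=\gamma(s)$.

\subsection{Normal extremals and the end-point map}
The structure is defined by a bracket-generating family $X_1,\dots,X_m$, which spans the distribution $\distr$. A control $u\in L^2([0,1],\R^m)$ determines the flow $P^u_{s,t}$, from time $s$ to time $t$, of the field $\sum_iu_iX_i$. \emph{Normal curves} are the projections of integral curves $\lambda_s$ of the Hamiltonian $H(\lambda)=\frac12\sum_i\langle\lambda,X_i\rangle^2$. We call $\lambda_t$ a \emph{lift at time $t$} of the curve. Sufficiently short arcs of a normal curve are the unique minimizers between their endpoints. The exponential map is $\exp_x=\pi\circ e^{\vec H}|_{T_x^*M}$.

Let $\gamma$ be normal. Its control of minimal norm is $u_i(s)=\langle\lambda_s,X_i\rangle$, and $\lambda_s=(P^u_{s,t})^*\lambda_t$. For a non-trivial interval $I$, set
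\[
V^I_t(\gamma):=\mathrm{span}\{(P^u_{s,t})_*X_i(\gamma_s)\mid s\in I,\ 1\le i\le m\}\subseteq T_{\gamma_t}M.
\]
We will use two facts repeatedly.
\begin{itemize}
\item[(F1)] For $t\in I$, the lifts at time $t$ of $\gamma|_I$ form the affine space $\lambda_t+(V_t^I)^\perp$.
\item[(F2)] The differential at $u$ of the end-point map $u\mapsto P^u_{s,t}(\gamma_s)$ is
\[
v\mapsto\int_s^t\sum_iv_i(\tau)(P^u_{\tau,t})_*X_i(\gamma_\tau)\,d\tau.
\]
Its image is $V^I_t$, where $I$ is the interval with endpoints $s,t$. Its composition with $\lambda_t$ is $v\mapsto\int_s^tu\cdot v$.
\end{itemize}

A pair $(x,y)$ lies outside $\cut(M)$ when it is joined by a unique geodesic, and this geodesic is $s\mapsto\exp_x(s\lambda)$ for a regular point $\lambda$ of $\exp_x$ (so it is not abnormal). In this case $\beta_t(x,y)$ is the ratio of the Jacobians at $\lambda$ of $\exp_x(t\,\cdot)$ and $\exp_x$, computed with respect to $\mis$. This follows from the area formula, see \cite[Sec.\ 5.2]{BR}.

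\subsection{Branching}
The link between branching and jumps of corank is due to Mietton and Rizzi \cite{MR}. Consider the following property:
\begin{equation}\label{eq:CC}
\text{for every normal curve $\gamma$, the space $V_t^I(\gamma)$ does not depend on $I$.}
\end{equation}
When it holds, we simply write $V_t(\gamma)$.

\begin{lemma}\label{l:branch}
If \eqref{eq:CC} fails, there is a normal curve such that $V_0^{[-\eps,0]}\ne V_0^{[-\eps,\eps]}$ for all small $\eps>0$. If $M$ is Lipschitz, then all geodesics are normal, and \eqref{eq:CC} is equivalent to non-branching.
\end{lemma}
\begin{proof}
Let $\xi$ annihilate $V^I_t$ but not $V^{[0,1]}_t$. Enlarge $I$ to a maximal subinterval of $[0,1]$ with this property. One of its endpoints lies in $(0,1)$. Moving the origin of time there, and reversing time if needed, proves the first claim. By (F1), suitable lifts $\lambda_0$ and $\lambda_0+\xi'$ then define normal curves which agree on $[-\eps,0]$ but not on $[-\eps,\eps]$. Both minimize for small $\eps$, so there is branching.

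Now let $M$ be Lipschitz. Let $u$ be the minimal control of a non-constant geodesic from $x$, and let $E(u)=P^u_{0,1}(x)$. For $v\in\ker D_uE$ and small $r\in\R$,
\[
\|u+rv\|^2\ge d^2(x,E(u+rv))\ge\|u\|^2-Cr^2.
\]
Thus $u\perp\ker D_uE$, which is the normal multiplier rule. Finally, if two geodesics agree on $I$, their lifts differ by an element of $(V^I_t)^\perp$. Under \eqref{eq:CC} the two geodesics coincide, by (F1).
\end{proof}

\section{Jacobi fields and distortion coefficients}\label{s:jacobi}

Let $\gamma$ be a normal geodesic with extremal $\lambda_s$. Being a point or a smooth embedded arc, it lies in a single chart, in which we write $\mis=\omega\,dx$. In canonical coordinates, the linearized Hamilton equations for the vertical and horizontal components of an $n$-tuple of Jacobi fields read
\begin{equation}\label{eq:jacobi}
\dot M=-AM-RN,\qquad \dot N=BM+A^*N,
\end{equation}
as in \cite[Sec.\ 3.2]{BR}. Here $R$ is symmetric, and $B=\sum_iX_iX_i^*\ge0$ has image $\distr_{\gamma_s}$. Let $f$ be a smooth function with $d_{\gamma_\tau}f=\lambda_\tau$ for some $\tau$. The differentials at $\gamma_\tau$ of the maps $z\mapsto e^{(s-\tau)\vec H}(d_zf)$ give a solution of \eqref{eq:jacobi} which is \emph{Lagrangian}, meaning that $M^*N=N^*M$. We define the \emph{Jacobian} of a Lagrangian solution as
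\[
j_s:=\omega(\gamma_s)\,|\det N(s)|.
\]

The next lemma holds on any complete structure, and $\gamma$ may be abnormal. As in \cite{CEMS,BR}, the source of the inequality is Minkowski's determinant theorem.

\begin{lemma}[Determinant inequality]\label{l:det}
Assume that $\gamma$ is the unique geodesic from $x$ to $y$, and that some Lagrangian solution has $j_s>0$ for all $s\in[0,1]$. Then, for $t\in(0,1)$,
\begin{equation}\label{eq:det}
j_t^{1/n}\ge \lb_{1-t}(y,x)^{1/n}j_0^{1/n}+\lb_t(x,y)^{1/n}j_1^{1/n}.
\end{equation}
Moreover, if $V_t^{[0,t]}(\gamma)\ne V_t^{[0,1]}(\gamma)$, then $\lb_t(x,y)=0$.
\end{lemma}
\begin{proof}
After multiplying the solution on the right by a constant matrix, we may assume that it comes from a function $f$ with $d_xf=\lambda_0$. For small $b\in\R^n$, let $f_b(z)=f(z)+b\cdot z$. Let $\gamma^b_s=\exp_x(s(\lambda_0+b))$ and $y_b=\gamma_1^b$.

\emph{Step 1: $\gamma^b$ is the unique geodesic from $x$ to $y_b$.} Since $N(s)$ is invertible on $[0,1]$, the method of characteristics yields a smooth solution of $\partial_sS+H(dS)=0$ with $S(0,\cdot)=f_b$. It is defined on a neighbourhood $W\subset[0,1]\times M$ of the graph of $\gamma$, which does not depend on $b$. A curve $c$ with control $u$ and graph in $W$ satisfies
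\[
\frac12\int_0^1|u|^2=S(1,c_1)-S(0,c_0)+\frac12\int_0^1\sum_i(u_i-X_iS)^2.
\]
Hence $\gamma^b$ is the only minimizer from $x$ to $y_b$ among such curves. By compactness and the uniqueness of $\gamma$, all geodesics from $x$ to $y_b$ have graph in $W$ when $b$ is small.

\emph{Step 2: reduction of order.} Let $(M_b,N_b)$ be the solution associated with $f_b$, with Jacobian $j^b_s$, and set
\[
G_b(s):=\int_0^sN_b^{-1}B\,(N_b^*)^{-1}\,d\tau,
\]
where $B$ is evaluated along $\gamma^b$. This is a non-decreasing family of symmetric matrices. Differentiating, and using $M_b^*N_b=N_b^*M_b$, one checks that $(M_bG_b+(N_b^*)^{-1},\,N_bG_b)$ solves \eqref{eq:jacobi}. Thus, up to constant invertible factors on the right, the Jacobi fields which are vertical at time $0$, respectively at time $1$, have horizontal components
\begin{equation}\label{eq:vertical}
N_b(s)G_b(s),\qquad\text{respectively}\qquad N_b(s)(G_b(1)-G_b(s)).
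\end{equation}

\emph{Step 3: $G_b(1)$ is invertible for a sequence $b\to0$.} The kernel of $G_b(1)$ is contained in the kernel of its integrand at $\tau=1$. By \eqref{eq:vertical}, the image of $d_{\lambda_0+b}\exp_x$ therefore contains $\distr_{y_b}$. Suppose that $G_b(1)$ is singular for all small $b$. Near a point where its rank is maximal, $\exp_x$ parametrizes a submanifold of positive codimension to which all the $X_i$ are tangent. This contradicts the bracket-generating condition.

\emph{Step 4: conclusion.} Along this sequence $(x,y_b)\notin\cut(M)$, and \eqref{eq:vertical} gives
\[
\beta_t(x,y_b)=\frac{j^b_t}{j^b_1}\,\frac{\det G_b(t)}{\det G_b(1)},\qquad
\beta_{1-t}(y_b,x)=\frac{j^b_t}{j^b_0}\,\frac{\det (G_b(1)-G_b(t))}{\det G_b(1)}.
\]
The function $\det^{1/n}$ is superadditive on non-negative symmetric matrices. This proves \eqref{eq:det} for $\gamma^b$, and we let $b\to0$.

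For the last claim, note that $\ker G_0(s)$ corresponds to the Jacobi fields which stay vertical on $[0,s]$. By \eqref{eq:jacobi} these annihilate $\distr$, so they leave the control unchanged to first order and are transported by its flow. Together with (F1), this identifies them with $(V_0^{[0,s]})^\perp$. Hence $\rank G_0(s)=\dim V_0^{[0,s]}$. Under the last hypothesis there is thus a vector $\xi$ with $G_0(t)\xi=0\ne G_0(1)\xi$. The eigenvalues of $G_b(1)^{-1}G_b(t)$ lie in $[0,1]$, so
\[
\frac{\det G_b(t)}{\det G_b(1)}\le\frac{\xi\cdot G_b(t)\xi}{\xi\cdot G_b(1)\xi}\longrightarrow0.\qedhere
\]
\end{proof}

\section{Optimal transport and absolute continuity}\label{s:OT}

In this section and the next, the assumptions of Theorem~\ref{t:main} are in force.

\subsection{Calibrated geodesics}
Let $K_i=\supp\mu_i$. Kantorovich duality \cite[Thm.\ 5.10]{Vil} provides continuous functions $\phi_i:K_i\to\R$ with $\phi_1(y)-\phi_0(x)\le\frac12d^2(x,y)$, where equality holds on the support of every optimal plan. Let $\mathcal G$ be the compact set of \emph{calibrated} geodesics, namely those from $K_0$ to $K_1$ whose endpoints give equality. Let $e_s(\gamma)=\gamma_s$.

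The following fact is contained in \cite[Thm.\ 3.2]{FR}. We recall the argument, to make clear that it does not require constant rank.

\begin{prop}\label{p:wellposed}
Almost every $x\in K_0$ is the initial point of exactly one curve of $\mathcal G$.
\end{prop}
\begin{proof}
Existence is clear. For $U$ in a countable base of relatively compact open sets, and rational $\delta>0$, consider on $U$ the function
\[
\phi(z)=\max\{\phi_1(y)-\tfrac12d^2(z,y)\mid y\in K_1,\ d(y,U)\ge\delta\},
\]
whenever the set is non-empty. These functions are locally Lipschitz. If a non-constant $\gamma\in\mathcal G$ starts at $x$, then one of them equals $\phi_0$ at $x$, with maximum attained at $\gamma_1$. If it is differentiable at $x$, then $\gamma_s=\exp_x(s\,d_x\phi)$, see \cite[Lemma 2.15]{Rif}. Two Lipschitz functions have the same differential almost everywhere on the set where they agree. This gives uniqueness among non-constant curves.

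On the set $\mathcal S$ of points which are constant calibrated curves, we have $|\phi_0(x)-\phi_0(x')|\le\frac12d^2(x,x')$. By the density theorem along the integral curves of $X_i$, it follows that $X_i\phi=0$ a.e.\ on $\mathcal S\cap\{\phi=\phi_0\}$. At such points $\exp_x(s\,d_x\phi)$ is constant. So, for a.e.\ $x\in\mathcal S$, no non-constant curve of $\mathcal G$ starts at $x$.
\end{proof}

We denote this curve by $s\mapsto T_s(x)$, and its law under $\mu_0$ by $\Pi$. The unique Wasserstein geodesic is then $\mu_s=(e_s)_\sharp\Pi$. For $t\in(0,1)$, define
\[
\phi_t(z):=\min_{x\in K_0}\Big\{\phi_0(x)+\frac{d^2(x,z)}{2t}\Big\}.
\]
By the triangle inequality, every $\gamma\in\mathcal G$ satisfies
\begin{equation}\label{eq:twosided}
\phi_1(\gamma_1)-\frac{d^2(z,\gamma_1)}{2(1-t)}\le\phi_t(z)\le\phi_0(\gamma_0)+\frac{d^2(\gamma_0,z)}{2t},\qquad z\in M,
\end{equation}
with equalities at $z=\gamma_t$. Suppose that $x$ attains the minimum for $z=\gamma_t$. Any minimizer from $x$ to $\gamma_t$, run over $[0,t]$ and followed by $\gamma|_{[t,1]}$, is then a calibrated geodesic. By non-branching it equals $\gamma$. This has two consequences. First, $e_t$ is injective on $\mathcal G$, so
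\begin{equation}\label{eq:mass}
\mu_t(e_t\Gamma')=\Pi(\Gamma')\le\mu_s(e_s\Gamma')\qquad\text{for all compact }\Gamma'\subseteq\mathcal G,\ s\in[0,1].
\end{equation}
Second, for $(t',z)$ close to $(t,\gamma_t)$, the minimum defining $\phi_{t'}(z)$ is attained close to $\gamma_0$. If $\gamma$ is not constant, $\phi_{t'}$ is therefore Lipschitz near $\gamma_t$, uniformly for $t'$ close to $t$.

\subsection{Anisotropic boxes}
We call \emph{block} a compact set $\Gamma\subset\mathcal G$ of non-constant curves which lie in one chart, which admit lifts in one compact subset of $T^*M$, and for which $k=\dim V_s(\gamma)$ is constant. The non-constant curves of $\mathcal G$ are covered by countably many blocks. Indeed, they are normal, and $\dim V_s$ is a lower semicontinuous function of the initial covector. Hence their initial covectors with a given value of $k$ form a locally closed, and so $\sigma$-compact, subset of $T^*M$.

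Fix a block $\Gamma$. We use the Euclidean structure of the chart, and write $|E|$ for Lebesgue measure. For $\gamma\in\Gamma$ and $s\in[0,1]$, set
\[
\|w\|^2_{\gamma,s}:=|w|^2+\dist(w,V_s(\gamma)),\qquad Q_s(\gamma,r):=\{\gamma_s+w\mid\|w\|_{\gamma,s}\le r\}.
\]
The function $\|\cdot\|^2_{\gamma,s}$ is convex, and $|Q_s(\gamma,r)|$ is comparable to $r^{2n-k}$ for $r\le1$. Below, the constants $C$ and $r_0$ depend on $\Gamma$, on a compact subinterval of $(0,1)$ containing $t$, and on a bound for the lift $p$ in the statement, if there is one.

\begin{lemma}[Two-sided expansion]\label{l:barrier}
Let $p$ be a lift at time $t$ of $\gamma\in\Gamma$. Then
\[
|\phi_t(\gamma_t+w)-\phi_t(\gamma_t)-p\cdot w|\le C\|w\|^2_{\gamma,t},\qquad |w|\le r_0.
\]
\end{lemma}
\begin{proof}
Let $u$ be the minimal control of $\gamma$, let $E(u)=P^u_{0,t}(\gamma_0)$, and let $w'$ be the orthogonal projection of $w$ on $V_t(\gamma)$. By (F2) and \eqref{eq:CC}, there is $v\in L^2([0,t],\R^m)$ with $D_uE(v)=w'$ and $\|v\|\le C|w'|$. The constant is uniform, because the maps $D_uE$ form a compact family of constant rank. By \eqref{eq:twosided} and (F2),
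\[
\phi_t(E(u+v))\le\phi_0(\gamma_0)+\frac12\int_0^t|u+v|^2=\phi_t(\gamma_t)+p\cdot w'+\frac12\|v\|^2.
\]
Moreover, $|E(u+v)-\gamma_t-w|\le C|w|^2+|w-w'|$. Since $\phi_t$ is Lipschitz near $\gamma_t$, the upper bound follows. The lower bound is proved in the same way, using $P^u_{1,t}(\gamma_1)$ and the first inequality in \eqref{eq:twosided}.
\end{proof}

The next lemma is our substitute for Mather's shortening lemma \cite[Ch.\ 8]{Vil}.

\begin{lemma}[Engulfing]\label{l:engulf}
Let $\gamma,\tilde\gamma\in\Gamma$ and $r\le r_0$. Assume that $Q_t(\gamma,r)$ meets $Q_t(\tilde\gamma,r)$. Then:
\begin{itemize}
\item[(a)] for all $s\in[0,1]$, the angle between $V_s(\gamma)$ and $V_s(\tilde\gamma)$ is at most $Cr$, and $Q_s(\tilde\gamma,r)\subset Q_s(\gamma,Cr)$;
\item[(b)] if $p$ is a lift of $\gamma$ at time $t$, then $\tilde\gamma$ has a lift $\tilde p\in p+V_t(\gamma)$ with $|\tilde p-p|\le Cr$.
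\end{itemize}
\end{lemma}
\begin{proof}
Let $z$ be a common point of the two boxes, and let $p_0,\tilde p_0$ be lifts at time $t$ in the compact set associated with $\Gamma$. On a ball of fixed radius centered at $z$, Lemma~\ref{l:barrier} gives $\Psi^-\le\phi_t\le\Psi^+$, where
\begin{align*}
\Psi^+(\gamma_t+w)&=\phi_t(\gamma_t)+p_0\cdot w+C\|w\|^2_{\gamma,t},\\
\Psi^-(\tilde\gamma_t+w)&=\phi_t(\tilde\gamma_t)+\tilde p_0\cdot w-C\|w\|^2_{\tilde\gamma,t}.
\end{align*}
It also gives $\Psi^+(z)-\Psi^-(z)\le4Cr^2$. Since $\Psi^+$ is convex and $\Psi^-$ is concave, some affine function lies between them on the ball. For $z+h$ in the ball, its slope $q$ satisfies
\[
(q-p_0)\cdot h\le\Psi^+(z+h)-\Psi^+(z)-p_0\cdot h+4Cr^2\le C'(\|h\|^2_{\gamma,t}+r^2).
\]
Taking $|h|$ of fixed size shows that $q$ is bounded. Taking $h\in V_t(\gamma)$ with $|h|=r$ shows that $q$ is within $Cr$ of $p_0+V_t(\gamma)^\perp$. The same argument applies to $\tilde\gamma$. By (F1), the two curves have bounded lifts $p_*,\tilde p_*$ with $|p_*-\tilde p_*|\le Cr$.

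Since also $|\gamma_t-\tilde\gamma_t|\le2r$, the corresponding extremals remain $Cr$-close on $[0,1]$. So do the controls $u,\tilde u$, and the linear maps in (F2). These maps have constant rank, hence their images are $Cr$-close. By Taylor's formula,
\[
\tilde\gamma_s-\gamma_s=(P^u_{t,s})_*(\tilde\gamma_t-\gamma_t)+\partial_uP^u_{t,s}(\gamma_t)(\tilde u-u)+O(r^2).
\]
The second term lies in $V_s(\gamma)$. The first lies in $V_s(\gamma)$ up to $O(r^2)$, because both $z-\gamma_t$ and $z-\tilde\gamma_t$ are within $O(r^2)$ of $V_t(\gamma)$. Thus $\|\tilde\gamma_s-\gamma_s\|_{\gamma,s}\le Cr$. With the bound on the angle, this gives (a).

For (b), let $\tilde p$ be the point where $\tilde p_*+V_t(\tilde\gamma)^\perp$ meets $p+V_t(\gamma)$. The estimate follows from $p\in p_*+V_t(\gamma)^\perp$ and the bound on the angle.
\end{proof}

\subsection{Absolute continuity}

\begin{prop}\label{p:ac}
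For all compact $\Gamma'\subseteq\Gamma$, all $s\in[0,1]$ and $t\in(0,1)$, we have $|e_s\Gamma'|\le C_t|e_t\Gamma'|$, with $C_t$ locally bounded on $(0,1)$. Consequently $\mu_t\ll\mis$.
\end{prop}
\begin{proof}
Choose a maximal disjoint family of boxes $Q_t(\gamma^i,r)$ with $\gamma^i\in\Gamma'$. By Lemma~\ref{l:engulf}, the boxes $Q_s(\gamma^i,Cr)$ cover $e_s\Gamma'$. Therefore $|e_s\Gamma'|$ is at most a constant times the measure of the $r$-neighbourhood of $e_t\Gamma'$. Letting $r\to0$ proves the estimate.

If $E$ is compact and negligible, then so is $e_0(\Gamma\cap e_t^{-1}E)$. Since $\mu_0\ll\mis$, we get $\Pi(\Gamma\cap e_t^{-1}E)=0$. The same holds for the set of constant curves, on which $e_t=e_0$. Hence $\mu_t(E)=0$.
\end{proof}

\section{Main Jacobian estimate}

The following result replaces the Monge-Amp\`ere equation.

\begin{theorem}[Main Jacobian estimate]\label{t:jac}
Fix $t\in(0,1)$. For $\Pi$-a.e.\ non-constant $\gamma$ there is a Lagrangian solution of \eqref{eq:jacobi}, along a normal extremal of $\gamma$, such that $j_s>0$ for all $s\in(0,1)$, and
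\begin{equation}\label{eq:jac}
\rho_t(\gamma_t)\,j_t\le\rho_s(\gamma_s)\,j_s
\end{equation}
for $s=0$, and also for $s=1$ if $\mu_1\ll\mis$.
\end{theorem}
\begin{proof}
It is enough to work in a block $\Gamma$. By Lusin's theorem, we may assume that each density $\rho_s$ appearing in \eqref{eq:jac}, including $\rho_t$, is finite, positive and continuous on $e_s\Gamma$. Let $K=e_t\Gamma$.

\emph{Step 1: choice of the geodesic.} The boxes $Q_t(\gamma,r)$ increase with $r$, shrink to points, have doubling volume, and satisfy Lemma~\ref{l:engulf}(a). Vitali's covering argument therefore gives the weak $(1,1)$ bound for the associated maximal function on $K$. Hence Lebesgue's differentiation theorem holds for these boxes at almost every point of $K$. By Proposition~\ref{p:ac}, for $\Pi$-a.e.\ $\gamma\in\Gamma$ the function $\phi_t$ is differentiable at $\gamma_t$, and $\gamma_t$ is a Lebesgue point, with respect to boxes, of both $\mathbf 1_K$ and $d\phi_t$. Fix such a $\gamma$, and let $p=d_{\gamma_t}\phi_t$. By Lemma~\ref{l:barrier} and (F1), $p$ is a lift of $\gamma$.

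For each $s$, take orthonormal coordinates $w=(w',w'')\in\R^k\times\R^{n-k}$ centered at $\gamma_s$, with $V_s(\gamma)=\R^k\times\{0\}$. Define
\[
\delta_r(w)=(rw',r^2w''),\qquad K^r=\delta_r^{-1}K,\qquad \phi^r(w)=\frac{\phi_t(\delta_rw)-\phi_t(0)-p\cdot\delta_rw}{r^2}.
\]
By the choice of $\gamma$, as $r\to0$ we have
\begin{equation}\label{eq:lebesgue}
\mathbf 1_{K^r}\to1\quad\text{and}\quad\partial_{w''}\phi^r\to0\qquad\text{in }L^1_{\mathrm{loc}}(\R^n).
\end{equation}

\emph{Step 2: blow-up of the potential.} Let $w\in K^r$, and let $\tilde\gamma\in\Gamma$ be the curve with $\tilde\gamma_t=\delta_rw$. By Lemma~\ref{l:engulf}, $\tilde\gamma$ has a lift $p+(r\alpha^r(w),0)$, and $V_t(\tilde\gamma)$ is the graph of a linear map $r\Omega^r(w):\R^k\to\R^{n-k}$. Both $\alpha^r$ and $\Omega^r$ remain bounded on bounded sets as $r\to0$. Lemma~\ref{l:barrier}, applied to $\tilde\gamma$, becomes
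\begin{equation}\label{eq:rescaled}
|\phi^r(w+h)-\phi^r(w)-\alpha^r(w)\cdot h'|\le C\big(|h'|^2+r^2|h''|^2+|h''-\Omega^r(w)h'|\big).
\end{equation}
This holds for $w\in K^r$ and $h$ in any given bounded sets, once $r$ is small, and $C$ does not depend on these sets.

By \eqref{eq:lebesgue}, $K^r$ becomes dense in every bounded set. Thus \eqref{eq:rescaled} and the Arzel\`a-Ascoli argument give a sequence $r\to0$ along which $\phi^r$ converges locally uniformly. By \eqref{eq:lebesgue} again, the limit is a function $F(w')$ of $w'$ alone.

Let $w_r\in K^r$ tend to an arbitrary $w\in\R^n$, and let $(\alpha,\Omega)$ be a limit point of $(\alpha^r(w_r),\Omega^r(w_r))$. Passing to the limit in \eqref{eq:rescaled} with $h''=\Omega h'$, we obtain
\[
|F(w'+h')-F(w')-\alpha\cdot h'|\le C|h'|^2,\qquad h'\in\R^k.
\]
It follows that $F\in C^{1,1}(\R^k)$ and $\alpha=\nabla F(w')$. In particular, $\alpha^r-\nabla F\to0$ uniformly on the intersection of $K^r$ with any fixed bounded set.

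\emph{Step 3: blow-up of the transport.} Consider the smooth map
\[
\Theta_s(w,\alpha)=\pi\circ e^{(s-t)\vec H}(w,\,p+(\alpha,0)),
\]
so that $\tilde\gamma_s=\Theta_s(\delta_rw,r\alpha^r(w))$. A variation of $(w',\alpha)$ moves the initial point along $V_t(\gamma)$ and changes the control. By (F2), its first-order effect lies in $V_s(\gamma)$. Hence, for suitable matrices,
\[
d_0\Theta_s(w,\alpha)=(a_sw'+b_s\alpha+a'_sw'',\ c_sw'').
\]
By Taylor's formula and Step 2, $\delta_r^{-1}\tilde\gamma_s-\Phi_s(w)\to0$ uniformly for bounded $w\in K^r$, where
\[
\Phi_s(w)=\big(a_sw'+b_s\nabla F(w'),\ c_sw''+q_s(w',\nabla F(w'))\big)
\]
and $q_s$ is quadratic. The map $\Phi_s$ is locally Lipschitz. At every point where $S=\nabla^2F(w')$ exists,
\[
\det d_w\Phi_s=\det(a_s+b_sS)\det c_s.
\]
This is also the Jacobian determinant at $0$ of the map
\[
z\mapsto\Theta_s(z,Sz')=\pi\circ e^{(s-t)\vec H}(d_zf),\qquad f(z)=p\cdot z+\tfrac12\,z'\cdot Sz'.
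\]
Thus, for almost every $w$, the function $j_s=\omega(\gamma_s)|\det d_w\Phi_s|$ is the Jacobian of a Lagrangian solution along $\gamma$. In particular it is continuous in $s$, and $j_t=\omega(\gamma_t)$.

\emph{Step 4: comparison of volumes.} For a closed ball $E\subset\R^n$, let $\Gamma^r=\Gamma\cap e_t^{-1}(\delta_rE)$. By \eqref{eq:lebesgue}, Step 3 and the area formula,
\[
\lim_r\frac{|e_t\Gamma^r|}{r^{2n-k}}=|E|,\qquad
\limsup_r\frac{|e_s\Gamma^r|}{r^{2n-k}}\le|\Phi_s(E)|\le\int_E|\det d_w\Phi_s|\,dw.
\]
We insert $\Gamma^r$ in \eqref{eq:mass} and use the continuity of the densities. Since $E$ is arbitrary, \eqref{eq:jac} holds for almost every $w$. Next we insert $\Gamma^r$ in Proposition~\ref{p:ac}, with the roles of $s$ and $t$ exchanged. For almost every $w$, this gives $|\det d_w\Phi_s|\ge1/C_s$ for all rational $s\in(0,1)$. Since $C_s$ is locally bounded and $j_s$ is continuous, $j_s>0$ on $(0,1)$. Any $w$ with both properties gives the required solution.
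\end{proof}

\subsection{Interpolation inequalities: proof of Theorem~\ref{t:main}}
Absolute continuity was proved in Proposition~\ref{p:ac}. Let $\gamma$ be as in Theorem~\ref{t:jac}, and let $\eps\in(0,1)$. By non-branching, the restriction of $\gamma$ to $[\eps t,1-\eps(1-t)]$ is the unique minimizer between its endpoints. After reparametrization on $[0,1]$, its position at time $t$ is still $\gamma_t$. We apply Lemma~\ref{l:det} to it and let $\eps\to0$. If $\mu_1\ll\mis$, then $j_0,j_1>0$ by \eqref{eq:jac}, and lower semicontinuity yields
\[
j_t^{1/n}\ge\lb_{1-t}(\gamma_1,\gamma_0)^{1/n}j_0^{1/n}+\lb_t(\gamma_0,\gamma_1)^{1/n}j_1^{1/n}.
\]
Together with \eqref{eq:jac}, this is \eqref{eq:main}. For general $\mu_1$, we discard the last term before taking the limit.

It remains to treat the set $\mathcal S$ of constant calibrated curves. By \eqref{eq:mass}, almost everywhere on $\mathcal S$ we have $\rho_t\le\rho_0$, and also $\rho_t\le\rho_1$ if $\mu_1\ll\mis$. Lemma~\ref{l:det}, applied to a constant curve with $f=0$, gives $\lb_{1-t}(x,x)^{1/n}+\lb_t(x,x)^{1/n}\le1$. The inequality follows. \qed

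\section{Geometric inequalities}

\subsection{Brunn-Minkowski inequality: proof of Theorem~\ref{t:BM}}
By inner regularity we may assume that $A$ and $B$ are compact. If both have positive measure, let $\mu_0,\mu_1$ be the normalized restrictions of $\mis$ to them. Then $\mu_t$ is concentrated on $Z_t(A,B)$, so
\[
\mis(Z_t(A,B))\ge\int\frac{d\mu_t}{\rho_t}=\int\frac{d\mu_0(x)}{\rho_t(T_t(x))},
\]
and we apply \eqref{eq:main}. If $\mis(B)=0<\mis(A)$, we take for $\mu_1$ a Dirac mass in $B$ and use the last assertion of Theorem~\ref{t:main}. The opposite case is symmetric, and there is nothing to prove if both sets are negligible. \qed

\subsection{Equivalence of inequalities: proof of Theorem~\ref{t:equiv}}
Taking $A=\{x\}$ shows that (ii) implies (iii). Taking $B=\mathcal B_r(y)$ shows that (iii) implies (i). Now assume (i), so that $\lb_t\ge t^N$ on the whole of $M\times M$.

Suppose that \eqref{eq:CC} fails, and consider the normal curve given by Lemma~\ref{l:branch}. For small $\eps$, its restriction to $[-\eps,\eps]$ is the unique minimizer between its endpoints. Moreover, the Lagrangian solution with $M(0)=0$ and $N(0)=\mathrm{id}$ has positive Jacobian there. By Lemma~\ref{l:det}, $\lb_{1/2}$ vanishes at the pair of endpoints, which is a contradiction. Hence \eqref{eq:CC} holds, the structure is non-branching, and Theorem~\ref{t:BM} gives (ii). \qed

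\section{An ill-posed Monge problem: proof of Theorem~\ref{t:counter}}

We will make the mass collapse onto a negligible set, and then split in two opposite directions. Splitting requires the potential to have a corner along the direction of the split. The first lemma provides a H\"older function with such a corner at every point of a set of positive measure. The direction varies with the point, as it does for Nikodym sets. The lemma is proved in Appendix~\ref{a:corners}.

\begin{lemma}[Corners on a set of positive measure]\label{l:corners}
There exist an integer $D\ge2$, constants $\theta\in(0,1)$ and $C_0$, a compact set $S\subset\R\times\R^D$ of positive measure, and Borel maps $\psi:\R^{1+D}\to[0,1]$ and $a:\R^{1+D}\to[0,1]^D$, such that for every $p\in S$:
\begin{itemize}
\item[(a)] $|\psi(q)-\psi(p)|+|a(q)-a(p)|\le C_0|q-p|^\theta$ for all $q\in\R^{1+D}$;
\item[(b)] $|\tau|+|a(q)-a(p)|\le C_0(\psi(q)-\psi(p))$ whenever $q=p+\tau(1,a(p))$ and $|\tau|\le1$.
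\end{itemize}
\end{lemma}

The second lemma will make the H\"older oscillation of $\psi$ small compared with the squared sub-Riemannian distance. It is in the spirit of Alberti's Lusin-type theorem \cite{Alb}, and is proved in Appendix~\ref{a:section}.

Fix an integer $\kappa\ge\max\{D,4/\theta\}$. Let $\G$ be the Carnot group of unipotent upper triangular matrices with indices $0,\dots,2\kappa+D$, whose first layer is the first superdiagonal. Let $d_\G$ be its left-invariant distance. Let $\F$ be the normal subgroup of matrices whose first $\kappa-1$ superdiagonals vanish.

\begin{lemma}[A H\"older section]\label{l:section}
There exist a totally disconnected compact set $\bar\Sigma\subset\G/\F$ of positive measure, and a continuous section over it with image $\Sigma\subset\G$, such that
\[
|f-f'|\le C\,d_\G(f\sigma,f'\sigma')^{\kappa/2}
\]
for all $\sigma,\sigma'\in\Sigma$ and all $f,f'$ in a given bounded subset of $\F$.
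\end{lemma}

\subsection{The structure}
Let $\zeta$ be a bounded smooth function on $\G/\F$ whose zero set is $\bar\Sigma$, and which vanishes there to infinite order. Let $\mathcal Y$ be the family of vector fields on $\G$ formed by a left-invariant orthonormal frame of the first layer and by the fields $\zeta Z_i$, where $Z_i$ is a left-invariant frame of $T\G$. This family, and the distance $d'$ it defines, are invariant under left translations by $\F$. We claim that
\begin{equation}\label{eq:compare}
d_\G(g,g')\le C\,d'(g,g')\qquad\text{if $g$ lies in a bounded subset of $\F\Sigma$ and }d'(g,g')\le1.
\end{equation}
Indeed, along a curve of $d'$-length $\delta$ starting from $g$ we have $\zeta=O(\delta^l)$ for every $l$. Suppressing the controls of the fields $\zeta Z_i$ therefore moves the endpoint by $O(\delta^l)$ in coordinates. When $l$ is the step of $\G$, this displacement is $O(\delta)$ for $d_\G$.

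Let $E_{ij}$ denote the elementary matrices, and consider the right-invariant fields
\[
\sA_i(g)=E_{\kappa,2\kappa+i}\,g\quad(1\le i\le D),\qquad \sB(g)=E_{0,\kappa}\,g.
\]
Their flows are left translations by elements of $\F$, and the $\sA_i$ commute. We single out the entries $x=f_{0,\kappa}$, $y_i=f_{0,2\kappa+i}$ and $z_i=f_{\kappa,2\kappa+i}$ of $f\in\F$. Since $\kappa\ge D$, the flows act on them by
\[
e^{v\cdot\sA}:(x,y,z)\mapsto(x,y,z+v),\qquad e^{\tau\sB}:(x,y,z)\mapsto(x+\tau,y+\tau z,z).
\]
Let $\mathcal K$ be the set of products $g=f\sigma$, where $\sigma\in\Sigma$, and $f\in\F$ has $p=(x,y)\in S$, $z=a(p)$, and all other free entries in $[0,1]$. This set is compact. It is negligible, because $z$ is determined by $p$. Put $\Psi(g)=\psi(p)$.

\begin{lemma}\label{l:key}
There is $C_1>0$ such that, for all $g,g'\in\mathcal K$ and $|v|,|\tau|\le1$,
\[
|v|+|\tau|\le C_0(\Psi(g)-\Psi(g'))+C_1\,d'(e^{v\cdot\sA}g,e^{\tau\sB}g')^2.
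\]
\end{lemma}
\begin{proof}
Let $\delta$ be the distance on the right. As the other terms are bounded, we may assume $\delta\le1$. Let $p,p'\in S$ correspond to $g,g'$, and let $q=p'+\tau(1,a(p'))$. By \eqref{eq:compare} and Lemma~\ref{l:section},
\[
|p-q|+|a(p)+v-a(p')|\le C\delta^{\kappa/2}.
\]
Since $\kappa\theta\ge4$, Lemma~\ref{l:corners}(a) gives $\psi(q)\le\psi(p)+C\delta^2$ and $|v|\le|a(q)-a(p')|+C\delta^2$. We conclude by Lemma~\ref{l:corners}(b) at the point $p'$.
\end{proof}

Fix a non-zero smooth function $\chi:\R\to[0,1]$ supported in $[1,2]$, and set $\chi_\pm(s)=\chi(\pm s)$. Our manifold is $M=\R_s\times\G$, with generating frame
\[
\partial_s,\qquad\chi_-(s)\sA_1,\dots,\chi_-(s)\sA_D,\qquad\chi_+(s)\sB,\qquad\mathcal Y.
\]
The frame is bracket-generating. The structure is complete, because the fields grow at most linearly in the matrix entries. Where $\zeta\ne0$ we have $\distr=TM$, and no abnormal curve can visit such a point. Thus abnormal curves project into the totally disconnected set $\bar\Sigma$. Each of them stays in the product of $\R$ with a single coset of $\F$, which proves (i).

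\subsection{The measures}
Denote the controls by $(u_0,u_\sA,u_\sB,u_{\mathcal Y})$. We fix a small $\eta\le C_0/(48C_1)$, and then a small $\eps\le\eta/(2C_0)$. For $\alpha\in\R^D$ with $|\alpha|\le\eps$, and $b=\pm\eps$, let
\[
h_{\alpha,b}=\sqrt{1-|\alpha|^2\chi_-^2-b^2\chi_+^2},\qquad\Delta(\alpha)=\alpha\int_\R\frac{\chi^2\,ds}{\sqrt{1-|\alpha|^2\chi^2}},
\]
and define $\Delta(b)$ by the same formula. For $g\in\mathcal K$, let $c_{\alpha,b,g}:\R\to M$ be the curve which passes through $(0,g)$ at time $0$, and whose control is the unit vector $(h_{\alpha,b},\alpha\chi_-,b\chi_+,0)$. Its $\G$-component equals $e^{-\Delta(\alpha)\cdot\sA}g$ when $s\le-2$, equals $g$ when $|s|\le1$, and equals $e^{\Delta(b)\sB}g$ when $s\ge2$. For $\xi=(r,\alpha,b,g)$, with $r\in[0,\frac12]$, put
\[
\gamma^\xi_t=c_{\alpha,b,g}(10t-5+r),\qquad\Lambda(\xi)=r+\eta\Psi(g).
\]
Identify $\mathcal K$ with the product of $S$, a cube and $\bar\Sigma$. Let $\nu$ be the probability measure under which all components of $\xi$ are independent and uniform. Let $\mu_0$ and $\mu_1$ be the laws of $\gamma_0^\xi$ and $\gamma_1^\xi$.

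The point $\gamma^\xi_1$ does not depend on $\alpha$, and $\gamma^\xi_0$ does not depend on $b$. For $\gamma_0^\xi$, the coordinate $s$ is $r$ plus a function of $|\alpha|$, we have $z=a(p)-\Delta(\alpha)$, and the remaining coordinates are those of $g$. The map $\Delta$ is a diffeomorphism near $0$. In the coordinates $f\sigma$, the Haar measure of $\G$ is the product of those of $\F$ and $\G/\F$. Therefore $\mu_0\in\mathcal P_c^{ac}(M)$, and $\gamma^\xi_0$ determines $(r,\alpha,g)$.

\begin{lemma}[Calibration]\label{l:calib}
Every horizontal curve from $\gamma_0^\xi$ to $\gamma_1^{\xi'}$ has length
\[
L\ge10+\Lambda(\xi')-\Lambda(\xi).
\]
If equality holds, then $g=g'$ and the curve is an arc of $c_{\alpha,b',g}$, up to parametrization.
\end{lemma}
\begin{proof}
We may assume $L\le10+r'-r+\eta\le12$, since otherwise the inequality is strict. The total increment of $s$ is at least $10+r'-r-11\eps^2$, so $L$ exceeds it by at most $\eta+11\eps^2$. For small $\eta$ and $\eps$, the curve therefore cannot return to $\{s\le-1\}$ after reaching $\{s\ge1\}$. For the same reason, its minimal control satisfies $\int|(u_\sA,u_\sB)|\le\frac12$. Define
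\[
v=\int\chi_-u_\sA-\Delta(\alpha),\qquad\tau=\Delta(b')-\int\chi_+u_\sB,
\]
so that $|v|,|\tau|\le1$. Let $L_1=\int|(u_0,u_\sA,u_\sB)|$ and $L_2=\int|u_{\mathcal Y}|$.

The family $\mathcal Y$ is invariant under the flows of $\sA_i$ and $\sB$, and the fields $\sA_i$ act before $\sB$. Hence the $\G$-component of the final point is
\[
e^{\Delta(b')\sB}g'=e^{(\Delta(b')-\tau)\sB}\,e^{(\Delta(\alpha)+v)\cdot\sA}\,\tilde g,\qquad\text{where}\quad d'(e^{-\Delta(\alpha)\cdot\sA}g,\tilde g)\le L_2.
\]
It follows that $d'(e^{v\cdot\sA}g,e^{\tau\sB}g')\le L_2$. Lemma~\ref{l:key} and our choice of constants give
\begin{equation}\label{eq:c1}
\eta(\Psi(g')-\Psi(g))\le-2\eps(|v|+|\tau|)+L_2^2/48.
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:c2}
L_1\ge\int h_{\alpha,b'}(s)\,ds+\alpha\cdot\int\chi_-u_\sA+b'\int\chi_+u_\sB=10+r'-r+\alpha\cdot v-b'\tau.
\end{equation}
To check the last identity, observe that for $v=0$ and $\tau=0$ the middle expression is the integral of the squared norm of the control along $c_{\alpha,b,g}|_{[r-5,0]}$ and $c_{\alpha',b',g'}|_{[0,r'+5]}$. Finally, $L^2\ge L_1^2+L_2^2$, so $L\ge L_1+L_2^2/24$. Combining this with \eqref{eq:c1} and \eqref{eq:c2}, we obtain
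\[
L\ge10+\Lambda(\xi')-\Lambda(\xi)+\eps(|v|+|\tau|)+L_2^2/48.
\]
If equality holds in the statement, then $v$, $\tau$ and $L_2$ vanish, so $g=g'$. Moreover \eqref{eq:c2} is an equality, which prescribes the direction of the control.
\end{proof}

\subsection{Conclusion}
By the gluing lemma, every plan between $\mu_0$ and $\mu_1$ is the law of $(\gamma_0^\xi,\gamma_1^{\xi'})$, for some pair $(\xi,\xi')$ with both marginals equal to $\nu$. By Lemma~\ref{l:calib}, the mean of $d$ under the plan is at least $10$. So the mean of $d^2$ is at least $100$.

For a unit vector $e\in\R^D$, define $T^e(\gamma_0^\xi)=\gamma_1^\xi$, where we choose $b=\eps\,\mathrm{sign}(\alpha\cdot e)$. This choice of $b$ is uniform and independent of $(r,g)$, so $T^e_\sharp\mu_0=\mu_1$. The map $T^e$ moves points by at most $10$, hence it is optimal. Different vectors $e$ give different maps, and the average of the plans induced by $T^e$ and $T^{-e}$ splits almost every point. This proves (ii).

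For any optimal plan, we must have $d=10$ and $\Lambda(\xi')=\Lambda(\xi)$ almost surely. By the equality case of Lemma~\ref{l:calib}, $g=g'$ and $r=r'$, and the only geodesic between the two points has midpoint $(r,g)$. Every Wasserstein geodesic is induced by a measure on geodesics whose endpoints form an optimal plan \cite[Ch.\ 7]{Vil}. Thus $\mu_{1/2}$ is concentrated on the negligible set $\R\times\mathcal K$, which proves (iii).

To obtain constant rank, take the product of $M$ with a torus having one angle for each of the fields $\chi_-\sA_i$, $\chi_+\sB$ and $\zeta Z_i$. Add to each of these fields the corresponding angular field. The new frame is pointwise independent and bracket-generating, and it defines a complete structure. The projection onto $M$ does not increase lengths, and the curves $\gamma^\xi$ lift with the same controls. Multiply $\mu_0$ and $\mu_1$ by the Haar probability measure of the torus. The maps $T^e$ lift to transport maps of cost at most $100$. Hence these lifts are optimal, and Wasserstein geodesics project onto Wasserstein geodesics. So (ii) and (iii) persist. \qed

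\appendix

\section{Corners: proof of Lemma~\ref{l:corners}}\label{a:corners}

We attach to each point a sequence of symbols, one for each scale. The function $\psi$ orders points lexicographically, according to which of their symbols vanish. The direction $a$ is corrected at each scale, so that moving along it can only raise a point in this order.

Let $D$ be a large even integer and $h=1/D$. Let $R\ge D^2$ be a large multiple of $D$. \emph{Grid cubes} are the half-open cubes of the lattice $R^{-1}\mathbb Z^D$, and \emph{unit cubes} are those of $\mathbb Z^D$. Set
\[
I=[\tfrac12,\tfrac12+h),\qquad W=[h,\tfrac12-h)\cup[\tfrac12+2h,1-h).
\]
For $1\le i\le D$, let $U_i\subset[0,1)^D$ consist of the points whose $i$-th coordinate is in $I$ and whose other coordinates are in $W$. Let $U_0$ be the rest of $[0,1)^D$. These sets are disjoint, and each is a union of grid cubes. Since $e^{-5}>1/200$, we can fix $D$ such that
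\[
1-|U_0|=(1-5h)^{D-1}\ge1/200,\qquad 8h\le2^{-1200}.
\]

Let $p=(x,y)\in\R\times\R^D$. Start from $a_0=0$ and $\ell_0=1$. Given $a_j$ and $\ell_j$, define the symbol $i_j\in\{0,\dots,D\}$ by
\[
\eta_j(p):=R^j(y-xa_j)\in U_{i_j}+\mathbb Z^D.
\]
Then, with $e_1,\dots,e_D$ the standard basis, put
\[
(a_{j+1},\ell_{j+1})=\begin{cases}(a_j,\ \ell_j)&\text{if }i_j=0,\\[2pt] \big(a_j+(4R^j\ell_j)^{-1}e_{i_j},\ 8h\ell_j\big)&\text{if }i_j\ne0.\end{cases}
\]
Thus $a_j$ and $\ell_j$ depend only on $i_0,\dots,i_{j-1}$. The quantity $R^j\ell_j$ grows at least by a factor $D$ at each step. Hence $a(p)=\lim_ja_j$ exists in $[0,1]^D$, and
\begin{equation}\label{eq:tail}
|a-a_j|_\infty\le3^{-j},\qquad R^j\ell_j|a-a_{j+1}|_\infty\le h/2.
\end{equation}
Finally, define
\[
\psi(p)=\sum_{j\,:\,i_j(p)=0}3^{-j-1}.
\]

\emph{Step 1: the set $S$.} Fix $x$, and prescribe the first $j$ symbols. For $l<j$, the map $\eta_l$ sends a half-open cube of side $R^{-l}$ onto a translate of $[0,1)^D$. This translate is covered by an array of $(R+1)^D$ grid cubes, which contains a full period. The number of those lying in $U_i+\mathbb Z^D$ is therefore at most
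\[
R^D|U_i|+(R+1)^D-R^D\le R^D(|U_i|+2D/R).
\]
By induction, the set of $y\in[0,1)^D$ with the prescribed symbols has measure at most $\prod_{l<j}(|U_{i_l}|+2D/R)$. Let $n_j$ be the number of non-zero symbols among the first $j$. For large $R$,
\[
\int_{[0,1)^D}2^{-n_j}\,dy\le\Big(1-\frac1{400}+\frac{2D(D+1)}R\Big)^j\le e^{-j/500}.
\]
Thus $\sum_je^{j/600}2^{-n_j}$ is finite for a.e.\ $p\in[0,1)^{1+D}$. At such points $\ell_j=(8h)^{n_j}=O(e^{-2j})$.

Next, let $\partial$ be the union of the boundaries of the grid cubes. There are at most $(D+1)^j$ possible values of $a_j$. So the set of $p\in[0,1)^{1+D}$ with $\dist(\eta_j(p),\partial)<c\,(2D+2)^{-j}$ has measure at most $2DRc\,2^{-j}$. For a small $c>0$, there is therefore a compact set $S$ of positive measure on which
\begin{equation}\label{eq:good}
\ell_j\le c^{-1}3^{-j}\quad\text{and}\quad\dist(\eta_j,\partial)\ge c\,(2D+2)^{-j}\qquad\text{for all }j.
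\end{equation}

\emph{Step 2: proof of (a).} Let $p\in S$ and $\lambda=R(2D+2)$. Suppose that $|q-p|\le c'\lambda^{-j}$, where $c'$ is a small fixed constant. By \eqref{eq:good} and induction, $q$ has the same symbols $i_0,\dots,i_j$ as $p$. The values of $\psi$ and $a$ at the two points then differ by $O(3^{-j})$. As both maps are bounded, (a) holds with $\theta=\log3/\log\lambda$.

\emph{Step 3: proof of (b).} Let $p\in S$ and $q=p+\tau(1,a(p))$, with $0<|\tau|\le1$. Suppose that $p$ and $q$ share their first $j$ symbols, and that $|\tau|\le\ell_j$. This is the case for $j=0$. We claim that
\begin{equation}\label{eq:alt}
\text{either}\quad i_j(q)=0\ne i_j(p),\qquad\text{or}\quad i_j(q)=i_j(p)\ \text{ and }\ |\tau|\le\ell_{j+1}.
\end{equation}

Assume first that $i=i_j(p)\ne0$. By \eqref{eq:tail},
\[
\eta_j(q)-\eta_j(p)=R^j\tau(a(p)-a_j)=\frac{\tau}{4\ell_j}e_i+w,\qquad|w|_\infty\le h/2.
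\]
Therefore $\eta_j(q)$ lies in the same unit cube as $\eta_j(p)$, and its coordinates other than the $i$-th are outside $I+\mathbb Z$. So $i_j(q)\in\{0,i\}$. If $i_j(q)=i$, then $|\tau|/(4\ell_j)\le3h/2$, which gives $|\tau|\le\ell_{j+1}$.

Assume now that $i_j(p)=0$. By \eqref{eq:good}, there is a first index $j'>j$ with $i_{j'}(p)\ne0$. For the point $p$ we have $a_{j'}=a_j$ and $\ell_{j'}=\ell_j$. The previous computation shows that the values of $R^{j'}(y-xa_j)$ at $p$ and $q$ lie in the same unit cube. Since $j'\ge j+1$, the points $\eta_j(p)$ and $\eta_j(q)$ lie in the same grid cube. Hence $i_j(q)=0$, while $\ell_{j+1}=\ell_j$. This proves \eqref{eq:alt}.

Since $\ell_j\to0$, the first alternative in \eqref{eq:alt} must occur for some $j$. For this index,
\[
\psi(q)-\psi(p)\ge3^{-j-1}-\sum_{l>j}3^{-l-1}=3^{-j}/6.
\]
On the other hand, $|\tau|\le\ell_j\le c^{-1}3^{-j}$ and $|a(q)-a(p)|_\infty\le2\cdot3^{-j}$. This proves (b). \qed

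\section{A H\"older section: proof of Lemma~\ref{l:section}}\label{a:section}

The quotient $\G/\F$, with the quotient distance $\bar d$, is a Carnot group. Its balls of radius $r$ have measure proportional to $r^Q$, for some $Q$. For $j\ge0$, fix an ordered maximal $2^{-j}$-separated subset $\mathcal N_j$ of the closed unit ball. It has $O(2^{jQ})$ points. Remove from the ball all the shells
\[
\{\bar g:\ |\bar d(\bar g,c)-2^{-j}|<\eps4^{-j}\},\qquad c\in\mathcal N_j,\quad j\ge0.
\]
The shells of level $j$ have total measure $O(\eps2^{-j})$. For small $\eps$, the remaining compact set $\bar\Sigma$ thus has positive measure.

For $\bar g\in\bar\Sigma$, let $c_j(\bar g)$ be the first point of $\mathcal N_j$ within distance $2^{-j}$ of $\bar g$. If two points of $\bar\Sigma$ are closer than $\eps4^{-j}$, they have the same $c_0,\dots,c_j$. The maps $c_j$ are therefore locally constant. They separate points, so $\bar\Sigma$ is totally disconnected.

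Choose successive lifts $\hat c_j\in\G$ of $c_j$, each depending only on $c_0,\dots,c_j$, such that
\[
d_\G(\hat c_j,\hat c_{j+1})=\bar d(c_j,c_{j+1})\le2^{1-j}.
\]
Their limit defines a section over $\bar\Sigma$. Points closer than $\eps4^{-j}$ have images within distance $2^{3-j}$, so the section is $\frac12$-H\"older. Let $\Sigma$ be its image.

Now let $\delta=d_\G(f\sigma,f'\sigma')$, which is bounded. The projections of $\sigma$ and $\sigma'$ are within distance $\delta$, so $d_\G(\sigma,\sigma')\le C\delta^{1/2}$. By left-invariance,
\[
d_\G(f\sigma,f'\sigma)\le\delta+d_\G(\sigma',\sigma)\le C\delta^{1/2}.
\]
Hence $\sigma^{-1}f^{-1}f'\sigma\in\F$ is within $d_\G$-distance $C\delta^{1/2}$ of the identity. Its off-diagonal entries are homogeneous of degree at least $\kappa$, so they are $O(\delta^{\kappa/2})$. Since $\sigma$ and $f$ range over bounded sets, $|f-f'|\le C\delta^{\kappa/2}$. \qed

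\end{document}
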